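\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\Per}{{\rm Per}}
\newcommand{\Aut}{{\rm Aut}}

\title{Limit periodicity and the Morse-Hedlund Theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37B51 (primary), 37B10, 37B52, 68R15}
\keywords{Nivat's conjecture, $\Z^d$-subshift, block complexity, finite rank, automorphism group, tiling cohomology}

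\begin{document}

\begin{abstract}
The direct analog of Nivat's conjecture fails in dimension $d\geq3$, even for minimal subshifts. We show that, at large scales, this failure has a single cause. Either a generic point of a minimal $\Z^d$-subshift is periodic on each line in some rational direction, with period depending on the line, or the subshift has at least $n^d-O(n^{d-1})$ patterns on the cube of side $n$. The leading constant is sharp. The same alternative governs the bound $Kn^d$ for arbitrary $K$. If the first case does not occur and this bound holds for infinitely many $n$, then the subshift has finite rank, finitely many ergodic measures, a virtually $\Z^d$ automorphism group, and finite dimensional rational cohomology, with bounds depending only on $K$ and $d$. No subshift satisfying such a bound carries a nontrivial mixing measure.
\end{abstract}

\maketitle

\section{Introduction}

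\subsection{Complexity and periodicity}
Let $\A$ be a finite alphabet and let $\Z^d$ act on $\A^{\Z^d}$ by $(T^ux)(v):=x(u+v)$. A {\em subshift} is a nonempty, closed, invariant set $X\subseteq\A^{\Z^d}$. It is {\em transitive} if some orbit is dense and {\em minimal} if every orbit is. For finite $D\subset\Z^d$, the {\em complexity} $P_X(D)$ is the number of patterns $x|_D$ with $x\in X$. We write $P_X(n)$ when $D=\{0,\dots,n-1\}^d$, and $P_x$ when $X$ is the orbit closure of $x$. A point $x$ is {\em periodic} if $T^px=x$ for some $p\neq0$. In dimension one, the complexity needed to avoid periodicity is known exactly:

\begin{theorem}[Morse-Hedlund~\cite{MH}]
If $x\in\A^\Z$ is not periodic, then $P_x(n)>n$ for all $n\geq 1$.
\end{theorem}

Nivat proposed that in the plane, length should be replaced by area:

\begin{conjecture*}[Nivat~\cite{N}]
If $x\in\A^{\Z^2}$ is not periodic, then $P_x(R)>|R|$ for every rectangle $R$.
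\end{conjecture*}

The weaker inequality $P_x(R)>c|R|$ was proved with $c=\frac1{144}$ by Epifanio, Koskas and Mignosi~\cite{EKM}, with $c=\frac1{16}$ by Quas and Zamboni~\cite{QZ}, and with $c=\frac12$ by Cyr and Kra~\cite{CK1}. Kari and Szabados~\cite{KS} obtained $c=1$ for all but finitely many rectangular shapes, and Kari and Moutot~\cite{KM} proved the conjecture for points of minimal subshifts. See~\cite{CG} for more recent work in the plane.

For $d\geq3$, no positive constant works. Sander and Tijdeman~\cite{ST} showed this using two skew lines. Lagarias and Pleasants~\cite[\S2]{LP} iterated their construction to obtain a minimal $\Z^3$-subshift with no periodic points for which the {\em complexity density}
$$
\kappa(X):=\liminf_{n\to\infty}\frac{P_X(n)}{n^d}
$$
is zero, and Cassaigne~\cite{Ca} showed that even the upper limit can vanish. Positive results have required further hypotheses. Lenz~\cite{Le} proved that $\kappa>0$ for aperiodic linearly repetitive systems. Cyr and Kra~\cite[\S3]{CK2} raised the problem in connection with measures invariant under $\times p_1,\dots,\times p_d$, and approached it through an expansiveness condition. A different extension of the Morse-Hedlund Theorem, at the scale $n^{d-1}$, is given in~\cite{DR}.

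We recover the volume bound in every dimension by allowing the period to vary from line to line.

\begin{definition}
For $p\in\Z^d\setminus\{0\}$, let $L_p$ be the set of $x\in\A^{\Z^d}$ such that for every $u\in\Z^d$, the sequence $(x(u+kp))_{k\in\Z}$ is periodic. A transitive subshift $X$ is {\em limit periodic} if $L_p\cap X$ is residual in $X$ for some $p\neq 0$.
\end{definition}

As in Nivat's conjecture, only one direction is involved. For $d=1$, a limit periodic subshift is just a periodic orbit. Setting $Q_m:=\{-m,\dots,m\}^d$, our first main result is:

\begin{theorem}\label{lower}
Let $X\subseteq\A^{\Z^d}$ be minimal and not limit periodic. Then there exists $m\in\N$ such that
$$
P_X(D+Q_m)>|D|\quad\text{for every nonempty finite }D\subset\Z^d.
$$
In particular, $P_X(n)>(n-2m)^d$ for all $n>2m$, and $\kappa(X)\geq1$.
\end{theorem}

The constant $1$ is sharp. The configurations $u\mapsto(x_1(u_1),\dots,x_d(u_d))$, with each $x_i$ in a fixed Sturmian subshift, form a minimal subshift with $P_X(n)=(n+1)^d$. It meets no $L_p$, since a Sturmian sequence is periodic along no arithmetic progression. Theorem~\ref{lower} is of interest for $d\geq3$, where the examples above show that ``limit periodic'' cannot be replaced by ``periodic.'' We do not know whether the collar $Q_m$ can be dropped for large cubes. Together with Lemma~\ref{nonergodic}, the theorem gives a version in all dimensions of the planar result of~\cite{CK2}, with total ergodicity in place of freeness:

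\begin{corollary}
If an infinite minimal subshift $X$ has an invariant probability measure that is ergodic for every $T^v$, $v\neq0$, then $\kappa(X)\geq1$.
\end{corollary}

\subsection{Beyond the threshold}
In dimension one, the Morse-Hedlund Theorem is the start of a rigidity theory for infinite minimal subshifts with $\kappa(X)<\infty$. Such a subshift has finitely many ergodic measures (Boshernitzan~\cite{Bo}, see also~\cite{CK4}), has finite rank~\cite{F,DDMP2}, and carries no mixing measure~\cite{F,Cr}. The group $\Aut(X)$ of homeomorphisms commuting with the shift is virtually $\Z$~\cite{CK3,DDMP1}. Julien~\cite{J} showed that when $d=1$, linear complexity forces the {\em hull} $\Omega_X:=(X\times\R^d)/\Z^d$ to have finite dimensional rational \v{C}ech cohomology. He asked whether complexity $O(n^d)$ has the same effect in dimension $d$~\cite[\S2.5]{Ad}.

These results rest on special words, return words and Rauzy graphs, which are one dimensional tools. We show that, once limit periodicity is excluded, they all hold in every dimension.

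A {\em partition into $N$ towers} is a partition $X=\bigsqcup_{i=1}^N\bigsqcup_{u\in S_i}T^uU_i$, with each $U_i$ clopen and each $S_i\subset\Z^d$ finite. Thus it is a local rule that tiles each point of $X$ using $N$ tiles. The sets $T^uU_i$ are its {\em levels}. Its {\em boundary} is the union of the levels $T^uU_i$ for which $u$ has a neighbor outside $S_i$. We say that $X$ has {\em rank at most $N$} if for every $\varepsilon>0$ there is a partition into at most $N$ towers whose levels have diameter less than $\varepsilon$ and whose boundary has measure less than $\varepsilon$ for every invariant probability measure. (The shapes $S_i$ need not be boxes.)

\begin{theorem}\label{structure}
For each $d\geq1$ there is a constant $C$ with the following property. If $X\subseteq\A^{\Z^d}$ is minimal and $\kappa:=\kappa(X)<\infty$, then either $X$ is limit periodic or all of the following hold:
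\begin{enumerate}[(i)]
\item $X$ has at most $C\kappa$ ergodic measures;
\item the shifts have index at most $C\kappa(\log2\kappa)^d$ in $\Aut(X)$;
\item $X$ has rank at most $C\kappa^2$;
\item $\dim\check H^k(\Omega_X;\Q)\leq C\kappa^{k+1}$ for $0\leq k\leq d$.
\end{enumerate}
\end{theorem}

In particular, Julien's question has a positive answer for every minimal subshift that is not limit periodic. The theorem makes no assertion about limit periodic systems, which include the Toeplitz subshifts, and Section~\ref{sec:example} shows that it is not enough to exclude periodic ones.

For invariant measures, minimality is not needed. Recall that $\mu$ is {\em partially rigid} if there are $c>0$ and $v_i\to\infty$ in $\Z^d$ such that $\liminf_i\mu(W\cap T^{-v_i}W)\geq c\mu(W)$ for all measurable $W$.

\begin{theorem}\label{measures}
Let $X\subseteq\A^{\Z^d}$ be any subshift with $\kappa(X)<\infty$. At most $C(1+\kappa(X))$ ergodic measures on $X$ have a support that is not limit periodic, where $C$ depends only on $d$, and each of these is partially rigid. The only mixing measures on $X$ are point masses.
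\end{theorem}

\subsection{A guide to the paper}
Section~\ref{sec:background} contains a criterion for limit periodicity and our geometric notation. In Section~\ref{sec:lower}, we prove Theorem~\ref{lower} by induction over the subgroups of $\Z^d$, using a theorem of Kari and Szabados. In Section~\ref{sec:atlas}, we show that at infinitely many scales, all patterns occur inside a bounded number of patterns of comparable size. This replaces the Rauzy graph. We apply it to measures and automorphisms in Section~\ref{sec:measures}, and to rank and cohomology in Section~\ref{sec:rank}. Section~\ref{sec:example} contains the example.

\section{Limit periodicity and local periods}\label{sec:background}

\subsection{Locked sets}
Each $L_p$ is an invariant Borel set. By the topological zero-one law, it is either meager or residual in a transitive subshift $X$. Hence if $X$ is not limit periodic, then $\bigcup_pL_p$ is meager in $X$. Note that the support of an ergodic measure is transitive.

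\begin{lemma}\label{nonergodic}
If $\mu$ is ergodic, is not a point mass, and has limit periodic support $X$, then some $T^v$ with $v\neq0$ is not ergodic for $\mu$.
\end{lemma}
\begin{proof}
Let $L_p$ be residual in $X$ and let $W$ be a cylinder with $0<\mu(W)<1$. The closed sets $F_q:=\bigcap_{k\in\Z}T^{kqp}W$, $q\geq1$, cover $W\cap L_p$. So some $F_q$ has nonempty interior in $X$. This set is $T^{qp}$-invariant and $0<\mu(F_q)<1$.
\end{proof}

\begin{definition}
A nonempty open set $W\subseteq X$ is {\em locked in $X$} if there exist a nonempty open $U\subseteq X$ and $p\neq0$ such that $T^{kp}U\subseteq W$ for all $k\in\Z$. Otherwise it is {\em unlocked}.
\end{definition}

\begin{lemma}\label{unlocked}
Suppose $X$ is transitive and not limit periodic. If $x\in X$ has a dense orbit, then all sufficiently small neighborhoods of $x$ are unlocked. If $X$ is minimal, then all nonempty open sets of sufficiently small diameter are unlocked.
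\end{lemma}
\begin{proof}
Translates and nonempty open subsets of an unlocked set are unlocked. So for both statements, it suffices to find one unlocked set. Suppose there is none.

Let $O_m$ be the set of $x\in X$ for which there are an open neighborhood $U$ and $p\neq0$ such that $T^{kp}y$ agrees with $x$ on $Q_m$ for all $y\in U$ and $k\in\Z$. This set is open, and by our assumption it is dense. Fix $x\in\bigcap_mO_m$ and let $U_m$ be the set of points agreeing with $x$ on $Q_m$. Choose $m_0<m_1<\cdots$ and nonzero vectors $p_1,p_2,\dots$ such that
$$
T^{kp_i}U_{m_i}\subseteq U_{m_{i-1}}\quad\text{for all }k\in\Z.
$$
Let $\Lambda_i$ be the group generated by $p_i,p_{i+1},\dots$. Applying these inclusions in decreasing order of the index, we have $T^\lambda x\in U_{m_{i-1}}$ for all $\lambda\in\Lambda_i$. The real spans of the $\Lambda_i$ decrease, and so stabilize at a nonzero rational subspace. If $p\neq0$ is an integer vector in this subspace, then every $\Lambda_i$ contains a nonzero multiple of $p$, and so $x\in L_p$. Thus $\bigcup_pL_p$ is residual, a contradiction.
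\end{proof}

\subsection{Geometric notation}
Given a {\em scale} $t\geq\sqrt d$, set $\|u\|:=|u|/t$, where $|u|$ is the Euclidean norm, and $B_r:=\{u\in\Z^d\colon\|u\|\leq r\}$. In our arguments the radii $r$ remain bounded while $t\to\infty$, and we omit $t$ from the notation. Write $x\sim_ry$ if $x$ and $y$ agree on $B_r$, and let $[x]_r$ be the cylinder of points $y\sim_rx$ in the subshift under discussion. We use without comment that $x\sim_ry$ implies $T^ux\sim_{r-\|u\|}T^uy$.

Define the set of {\em local periods}
$$
\Per(x;r,s):=\{p\in B_s\colon T^px\sim_rx\sim_rT^{-p}x\}.
$$
It depends only on $x|_{B_{r+s}}$, decreases as $r$ grows, and contains each $p\in B_s$ with $T^px\sim_{r+s}x$. Let $\Lambda(x;r,s)$ be the group it generates and $V(x;r,s)$ its real span.

\begin{lemma}\label{periods}
Let $\Lambda=\Lambda(x;r,s)$. Every point of $V(x;r,s)$ is within distance $ds/2$ of $\Lambda$. If $u,u'\in B_{r-2ds}$ and $u'-u\in\Lambda$, then $x(u)=x(u')$.
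\end{lemma}
\begin{proof}
For the first statement, round coordinates in a basis of local periods. For the second, we use the Steinitz Lemma~\cite{GS}: vectors in $\R^d$ of norm at most $c$ and sum zero can be ordered so that all partial sums have norm at most $dc$. Write $u'-u=p_1+\dots+p_N$ with $p_i\in\Per(x;r,s)$, and apply this to the vectors $p_i-(u'-u)/N$. After reordering, each point $u+p_1+\dots+p_j$ is within $2ds$ of the segment $[u,u']$, and so lies in $B_r$. Hence $x$ takes the same value at all of these points.
\end{proof}

\section{The lower bound on complexity}\label{sec:lower}

\subsection{Invariant factors}
We use the following result from~\cite[\S\S2--3]{KS}.

\begin{theorem}[Kari and Szabados]\label{KSthm}
If $h\colon\Z^k\to\Z$ takes finitely many values and $P_h(D)\leq|D|$ for some nonempty finite $D$, then there are nonzero $v_1,\dots,v_l\in\Z^k$ such that $(T^{v_1}-1)\cdots(T^{v_l}-1)h=0$.
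\end{theorem}

Let $\Gamma\cong\Z^k$ and let $\xi$ be a function on $\Gamma$ with finitely many values. A {\em block image} of $\xi$ is a function of the form $\gamma\mapsto\Phi((T^\gamma\xi)|_S)$, with $S\subset\Gamma$ finite. A block image of a block image of $\xi$ is again a block image of $\xi$. A subgroup $\Lambda\subseteq\Gamma$ is {\em primitive} if $\Gamma/\Lambda$ is torsion free.

\begin{lemma}\label{factor}
If $\xi$ has an infinite orbit, then there exist a proper primitive subgroup $\Lambda\subset\Gamma$ and a $\Lambda$-invariant block image $h$ of $\xi$ such that, viewing $h$ as a function on $\Gamma/\Lambda$, we have $P_h(D)>|D|$ for every nonempty finite $D\subset\Gamma/\Lambda$.
\end{lemma}
\begin{proof}
Among the block images of $\xi$ with infinite orbit, choose $g$ whose stabilizer $\Lambda_0$ has maximal rank. This rank is less than $k$. Let $\Lambda\supseteq\Lambda_0$ be the primitive subgroup of the same rank, and let $G$ be the finite group $\Lambda/\Lambda_0$.

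We first find a $\Lambda$-invariant block image with infinite orbit. For finite $S\subset\Gamma$, the set valued function
$$
h_S(u):=\{(T^{u+\lambda}g)|_S\colon\lambda\in G\}
$$
is a $\Lambda$-invariant block image of $\xi$. The functions $T^\lambda g$, $\lambda\in G$, are distinct, so we can choose $S$ with $|h_S(0)|=|G|$. If $h_S$ has infinite orbit, set $h:=h_S$. Otherwise its stabilizer $\Gamma'$ has finite index, and $|h_S(u)|=|G|$ for all $u\in\Gamma'$. Let $e_1,\dots,e_k$ be a basis of $\Gamma'$, and let $S'$ be a finite set containing $S$, each $S+e_i$, and a set of representatives of $\Gamma/\Gamma'$. If $\gamma$ fixes $h_{S'}$, then for each $u\in\Gamma'$ there is $\lambda(u)\in G$ with
$$
(T^{u+\gamma}g)|_{S'}=(T^{u+\lambda(u)}g)|_{S'}.
$$
Restricting to $S+e_i$ and using $|h_S(u+e_i)|=|G|$, we get $\lambda(u)=\lambda(u+e_i)$. So $\lambda(u)$ is a constant $\lambda$, whence $T^\gamma g=T^\lambda g$ and $\gamma\in\Lambda$. Thus $h:=h_{S'}$ has infinite orbit.

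Label the values of $h$ by distinct integers and view $h$ as a function on $\Gamma/\Lambda$. Suppose $P_h(D)\leq|D|$ for some $D$, and take $v_1,\dots,v_l$ from Theorem~\ref{KSthm}. Apply the operators $T^{v_i}-1$ to $h$ one at a time, and let $f$ be the last function in this sequence with infinite orbit. Then $(T^v-1)f$ has finite orbit for some nonzero $v\in\Gamma/\Lambda$, and so is fixed by some $Nv$ with $N\geq1$. Therefore $(T^{Nv}-1)f=\sum_{i=0}^{N-1}T^{iv}(T^v-1)f$ is fixed by $Nv$. This means that $f$ is affine along every progression of step $Nv$. As $f$ is bounded, it is fixed by $Nv$. So $f$ is a block image of $\xi$ with infinite orbit whose stabilizer in $\Gamma$ has larger rank than $\Lambda_0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{lower}}
Translation by $\Lambda$ fixes each pattern of $h$, but continues to produce new patterns of $X$, and so the two counts multiply. A planar form of this count appears in~\cite{KS}. To iterate it, we need uniformity, and this comes from minimality.

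For a primitive subgroup $\Gamma\neq0$ of $\Z^d$ and $m\in\N$, let $\G(\Gamma,m)$ be the set of $x\in X$ such that
$$
\#\{(T^\gamma x)|_{D+Q_m}\colon\gamma\in\Gamma\}>|D|\quad\text{for every nonempty finite }D\subset\Gamma.
$$
This is a $G_\delta$ set. We show by induction on the rank of $\Gamma$ that $\G(\Gamma,m)$ is residual for some $m=m(\Gamma)$. The theorem follows by taking $\Gamma=\Z^d$.

Let $X_0$ be the set of $x\in X\setminus\bigcup_pL_p$ whose entire $\Z^d$-orbit lies in $\G(\Lambda,m(\Lambda))$ for every nonzero primitive $\Lambda$ of smaller rank than $\Gamma$. This set is residual. Fix $x\in X_0$ and a nonzero $p\in\Gamma$. Since $x\notin L_p$, there exists $u\in\Z^d$ such that the function $\xi(\gamma):=x(u+\gamma)$ on $\Gamma$ has infinite orbit. Take $\Lambda$ and $h$ from Lemma~\ref{factor}, noting that $\Lambda$ is primitive in $\Z^d$. Choose $m$ such that $h(\gamma)$ is a function of $(T^\gamma x)|_{Q_m}$ and, if $\Lambda\neq0$, such that $m\geq m(\Lambda)$.

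We claim that $x\in\G(\Gamma,m)$. Let $D\subset\Gamma$ be finite and nonempty, and suppose it meets exactly $N$ cosets of $\Lambda$. Choose $a\in D$ such that $D_0:=(D-a)\cap\Lambda$ is as large as possible, so that $|D|\leq N|D_0|$. By Lemma~\ref{factor}, there are $\gamma_0,\dots,\gamma_N\in\Gamma$ for which the patterns $(T^{\gamma_i}h)|_D$ are distinct. Consider the families
$$
\mathcal F_i:=\{(T^{\gamma_i+\lambda}x)|_{D+Q_m}\colon\lambda\in\Lambda\}.
$$
The block code sends every member of $\mathcal F_i$ to $(T^{\gamma_i+\lambda}h)|_D=(T^{\gamma_i}h)|_D$, and so the families are disjoint. Each has at least $|D_0|$ members. This is trivial if $\Lambda=0$, and otherwise follows from $T^{\gamma_i+a}x\in\G(\Lambda,m(\Lambda))$. We obtain at least $(N+1)|D_0|>|D|$ patterns, proving the claim.

Thus $X_0\subseteq\bigcup_m\G(\Gamma,m)$, and so some $\G(\Gamma,m)$ is dense in a nonempty open set $U$. By minimality, $X=\bigcup_{u\in Q_l}T^{-u}U$ for some $l$. For $u\in Q_l$, we have $T^{-u}\G(\Gamma,m)\subseteq\G(\Gamma,m+l)$. Hence $\G(\Gamma,m+l)$ is a dense $G_\delta$, completing the induction.\hfill\qedsymbol

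\section{Thick points and atlases}\label{sec:atlas}

Fix $\rho\geq1$ and set $\bar\rho:=\rho+5d(d+1)$. Call $z$ {\em thick} if $\Per(z;\bar\rho,1)=\{0\}$. For such a point,
\begin{equation}\label{thick}
u,u'\in B_{1/2}\ \text{ and }\ T^uz\sim_{\bar\rho+2}T^{u'}z\quad\Longrightarrow\quad u=u'.
\end{equation}
Thus a thick point accounts for a definite proportion of $t^d$ patterns. This is the pigeonhole argument behind~\cite{EKM,QZ}. Patterns with short periods can account for far fewer, and the key step is to extend them to thick ones.

\begin{proposition}\label{descent}
Let $Y$ be a subshift and $y\in Y$. If $[y]_\rho$ is unlocked in $Y$, then it contains a thick point.
\end{proposition}
\begin{proof}
Set $r_i:=\rho+5d(i+1)$. We find $y_0,\dots,y_d\in[y]_\rho$ with $\dim V(y_i;r_i,1)\leq d-i$, and then $y_d$ is thick. Take $y_0:=y$. Given $y_i$ with $i<d$, set $V:=V(y_i;r_i,1)$ and $U:=[y_i]_{r_i+1}$. If $V=0$, take $y_{i+1}:=y_i$. Otherwise, note that every $z\in U$ satisfies $V(z;r_{i+1},1)\subseteq V$. If the inclusion is strict for some $z$, we can take $y_{i+1}:=z$. So suppose that
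$$
V(z;r_{i+1},1)=V\neq0\quad\text{for all }z\in U.
$$

Fix $z\in U$ and let $S:=\{\lambda\in V\cap\Z^d\colon T^\lambda z\in U\}$. We claim that every $v\in V$ is within distance $d$ of $S$. Suppose $\lambda\in S$ and $\|v-\lambda\|>d$. By Lemma~\ref{periods}, there exists $\nu\in\Lambda(T^\lambda z;r_{i+1},1)$ within $d/2$ of the vector $d(v-\lambda)/\|v-\lambda\|$. Since
$$
r_i+1+\|\nu\|\leq r_i+1+3d/2\leq r_{i+1}-2d,
$$
the same lemma gives $T^{\lambda+\nu}z\sim_{r_i+1}T^\lambda z$. So $\lambda+\nu\in S$, and this point is closer to $v$ by at least $d/2$. Starting from $0\in S$ and iterating proves the claim.

Fix a nonzero $p\in\Per(y_i;r_i,1)$. Then $z(w+p)=z(w)$ for all $w\in S+B_{r_i}$. By the claim, $S+B_{r_i}$ contains $B_\rho+\Z p$, and so $T^{kp}z\sim_\rho z$ for all $k\in\Z$. As $z\in U$ was arbitrary, $T^{kp}U\subseteq[y]_\rho$ for all $k$, contradicting the hypothesis.
\end{proof}

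\begin{proposition}\label{atlas}
Suppose $\kappa(X)<\infty$. There exist a positive integer $M\leq C(d,\rho)(1+\kappa(X))$ and arbitrarily large scales $t$ such that
\begin{equation}\label{good}
P_X(B_{\bar\rho+5})\leq M|B_{1/2}|.
\end{equation}
At each such scale there are $z_1,\dots,z_M\in X$ with the following property. If $Y\subseteq X$ is a subshift, $y\in Y$, and $[y]_\rho$ is unlocked in $Y$, then
\begin{equation}\label{charted}
y\sim_\rho T^uz_j\quad\text{for some }j\leq M\text{ and }u\in B_1.
\end{equation}
\end{proposition}
\begin{proof}
For infinitely many $n$, we have $P_X(n)\leq(1+\kappa(X))n^d$. Taking $t:=(n-1)/(2\bar\rho+10)$, the ball $B_{\bar\rho+5}$ fits in a cube of side $n$, while $|B_{1/2}|\geq c(d,\rho)n^d$ for large $n$. This gives~\eqref{good}.

Choose a maximal family of thick points $z_j\in X$ such that the patterns $(T^uz_j)|_{B_{\bar\rho+2}}$ are distinct as $j$ and $u\in B_{1/2}$ vary. By~\eqref{good}, it has at most $M$ members. By~\eqref{thick} and maximality, each thick $z\in X$ satisfies $T^uz\sim_{\bar\rho+2}T^{u'}z_j$ for some $j$ and $u,u'\in B_{1/2}$, and so $z\sim_\rho T^{u'-u}z_j$. Now apply Proposition~\ref{descent}, and add arbitrary points to make the number of members exactly $M$.
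\end{proof}

We call these scales {\em good}, the points $z_1,\dots,z_M$ an {\em atlas}, and a point $y$ satisfying~\eqref{charted} {\em charted}. By Lemma~\ref{unlocked}, if $X$ is minimal and not limit periodic, then at all large good scales every point is charted. In each application, $\rho$ depends only on $d$. So in the setting of Theorem~\ref{structure}, we have $M\leq C\kappa$, because $\kappa\geq1$ by Theorem~\ref{lower}.

\section{Measures and automorphisms}\label{sec:measures}

\subsection{Proof of Theorem~\ref{measures} and Theorem~\ref{structure}(i)}
If $\mu$ is ergodic and its support is not limit periodic, then almost every point has a dense orbit in the support. By Lemma~\ref{unlocked} and Proposition~\ref{atlas}, almost every point is charted at all sufficiently large good scales.

\subsubsection{Counting measures}
Take $\rho=1$. Let $\mu_1,\dots,\mu_N$ be distinct measures of this type. They are mutually singular, so there are disjoint clopen sets $E_i$ with $\mu_i(E_i)>\frac12$. Choose a $\mu_i$-typical point $y_i$ for each $i$. At a large good scale, $y_i\sim_1T^{u_i}z_{j_i}$ with $u_i\in B_1$. By the ergodic theorem, $T^vy_i\in E_i$ for at least half of the $v\in B_{1/2}$, and for these $v$ we also have $T^{v+u_i}z_{j_i}\in E_i$. Since the $E_i$ are disjoint, the resulting pairs $(j_i,v+u_i)$ are all distinct. Thus $\frac N2|B_{1/2}|\leq M|B_{3/2}|$, and letting $t\to\infty$ gives $N\leq2\cdot3^dM$. In particular, this proves Theorem~\ref{structure}(i).

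\subsubsection{Partial rigidity}
Take $\rho=25$ and let $\mu$ be one of these measures. Say that $z_j$ {\em repeats} if $T^{v_j}z_j\sim_2z_j$ for some $v_j$ with $1\leq\|v_j\|\leq12$, and fix one such $v_j$. If $T^pz_j\sim_3z_j$ for a nonzero $p\in B_{12}$, then $z_j$ repeats, as we can use the first multiple of $p$ of norm at least $1$. Hence if $z_j$ does not repeat, then for each $i$ there is at most one $w\in B_6$ with $T^wz_i\sim_{15}z_j$. Call these vectors $w$ {\em transitions}. Let $\Delta$ consist of the vectors $v_j$ and of those sums of at most $M$ transitions that have norm at least $1$. Then $|\Delta|\leq M':=M+(M^2+1)^M$.

Fix $e\in\Z^d$ with $3\leq\|e\|\leq4$. At a large good scale, the set of $x$ for which $x,T^ex,\dots,T^{Me}x$ are all charted has measure at least $\frac12$. For such $x$, there are $c_l\in le+B_1$ and indices $j_l$ with $T^{c_l}x\sim_{24}z_{j_l}$ for $0\leq l\leq M$. We claim that $T^{v+c_l}x\sim_2T^{c_l}x$ for some $l$ and some $v\in\Delta$. If some $z_{j_l}$ repeats, take $v=v_{j_l}$. Otherwise each $c_{l+1}-c_l$ is a transition, and we take $v=c_{l'}-c_l$, where $l<l'$ and $j_l=j_{l'}$.

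By the claim, $T^{le}x$ lies in $E_v:=\{y\colon T^vy\sim_1y\}$. So some $v\in\Delta$ satisfies $\mu(E_v)\geq c:=1/(2(M+1)M')$. If $W$ is clopen and $t$ is large, then for all $u\in B_{1/2}$,
$$
E_v\cap T^{-u}W\subseteq T^{-u}(W\cap T^{-v}W).
$$
Averaging over $u$ and using the mean ergodic theorem, $\mu(W\cap T^{-v}W)\geq c\mu(W)-o(1)$ as $t\to\infty$ through good scales. By approximation, this holds for all measurable $W$. Since $|v|\geq t$, the measure $\mu$ is partially rigid.

\subsubsection{Mixing}
A measure of the above type is not supported on a finite orbit, and so is nonatomic. Taking $W$ with $0<\mu(W)<c$ shows that it is not mixing. Any other ergodic measure is either a point mass or, by Lemma~\ref{nonergodic}, not mixing.\hfill\qedsymbol

\subsection{Proof of Theorem~\ref{structure}(ii)}
From here through Section~\ref{sec:rank}, $X$ is minimal and not limit periodic, and $t$ is a large good scale. Take $\rho=1$, and set $L:=\lfloor\log_2M\rfloor+1$ and $\delta:=1/(2L)$. As in~\cite{CK3}, we follow the images of a pattern that extends uniquely. Say that $\varphi\in\Aut(X)$ has {\em range at most $r$} if $(\varphi x)(0)$ and $(\varphi^{-1}x)(0)$ depend only on $x|_{B_r}$. Ranges add under composition.

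\begin{lemma}\label{images}
There is a cylinder $U$ of radius at least $1$ whose translates are pairwise distinct, and which has at most $M|B_{1/2}|$ distinct images under the automorphisms of range at most $\delta$.
\end{lemma}
\begin{proof}
By Lemma~\ref{unlocked} and Proposition~\ref{descent}, there is a thick point $z$. Set $b:=\bar\rho+3$. Suppose $y,y'\in[z]_b$ and $T^uy\sim_{b+2}T^{u'}y'$ with $u,u'\in B_{1/2}$. Then $u=u'$ by~\eqref{thick}, and so $y\sim_{b+1}y'$. By~\eqref{good}, it follows that $[z]_b$ contains at most $M$ cylinders of radius $b+1$.

Increase the radius from $b$ to $b+1$ in $L$ steps of size $2\delta$, each time passing to a subcylinder that contains the fewest cylinders of radius $b+1$. Since $2^L>M$, at some step there is only one subcylinder. This gives $U=[y]_s=[y]_{s+2\delta}$ with $b\leq s\leq b+1-2\delta$. Since $U$ is unlocked, $T^pU\neq U$ for $p\neq0$.

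If $\varphi$ has range at most $\delta$, then $\varphi[y]_{s+2\delta}\subseteq[\varphi y]_{s+\delta}\subseteq\varphi[y]_s$. So $\varphi U$ is a single cylinder of radius $s+\delta$, and~\eqref{good} bounds the number of these.
\end{proof}

Suppose $\varphi_1,\dots,\varphi_N$ lie in distinct cosets of the group of shifts and $N>M(4L)^d$. For large $t$, the automorphisms $T^u\varphi_i$ with $u\in B_{\delta/4}$ have range at most $\delta$, and $N|B_{\delta/4}|>M|B_{1/2}|$. So two of them send $U$ to the same set. As the translates of $U$ are distinct, these two have different indices $i$ and $j$. Thus
$$
\theta U=T^vU,\quad\text{where }\theta=\varphi_j^{-1}\varphi_i\text{ is not a shift and }\|v\|\leq\delta/2.
$$
Pass to a sequence of good scales $t\to\infty$ along which $\theta$ is constant. If $v$ were constant along a subsequence, then $T^{-v}\theta$ would preserve sets of arbitrarily small diameter. It would then have a fixed point and, by minimality, be the identity. Hence $|v|\to\infty$.

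Choose $R>0$, independent of $t$, such that $\theta$ has range at most $R/t$. For $u\in B_{\delta/4}$ and $0\leq k\leq\delta t/(2R)$, the automorphism $T^u\theta^k$ has range at most $\delta$ and sends $U$ to $T^{u+kv}U$. The points $kv$ advance in steps of norm at most $\delta/2$ along a segment of norm $\lfloor\delta t/(2R)\rfloor|v|/t$, which tends to infinity. So the number of distinct vectors $u+kv$, divided by $|B_{\delta/4}|$, tends to infinity. This contradicts Lemma~\ref{images}. Therefore the index is at most $M(4L)^d$.\hfill\qedsymbol

\section{Rank and cohomology}\label{sec:rank}

\subsection{Proof of Theorem~\ref{structure}(iii)}
We sort the sites of a configuration by the dimension $k$ of their space of local periods, and cut each region into fundamental domains for these periods. Set $g:=10d$ and, for $0\leq k\leq d$,
$$
a_k:=g+4g(d-k),\qquad b_k:=a_k+2g.
$$
Take an atlas with $\rho:=b_0+g$, and abbreviate $V_r(x):=V(x;r,2)$.

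\subsubsection{Tubes}
Call $x$ {\em $k$-regular} if $V_{a_k}(x)$ and $V_{b_k}(x)$ both have dimension $k$. They are then the same space $V=V(x)$. Let $\mathcal N$ be the set of sites within distance $a_k+g$ of $V$. By Lemma~\ref{periods}, each site of $\mathcal N$ is congruent modulo $\Lambda(x;b_k,2)$ to a site of $\mathcal N\cap B_{a_k+g+d}$, and there is a unique $\Lambda(x;b_k,2)$-invariant function
$$
\tau_k(x)\colon\mathcal N\to\A
$$
that agrees with $x$ on $\mathcal N\cap B_{b_k-4d}$. We call it the {\em tube} of $x$. Regularity and the tube depend only on $x|_{B_{b_k+2}}$. Conversely, the tube determines $V$ and $x|_{B_{a_k+g}}$.

\begin{lemma}\label{consistent}
If $x$ and $T^vx$ are $k$-regular and $\|v\|\leq2d$, then $V(T^vx)=V(x)$. If in addition $v\in V(x)$, then $\tau_k(T^vx)=T^v\tau_k(x)$.
\end{lemma}
\begin{proof}
The first statement follows from $V_{b_k}(x)\subseteq V_{a_k}(T^vx)$. For the second, set $f:=\tau_k(T^vx)$ and $f':=T^v\tau_k(x)$. They agree on $\mathcal N\cap B_{b_k-6d}$, and $b_k-6d\geq a_k+g+d+2$. Let $p\in\Per(x;b_k,2)$ and $u\in\mathcal N$. Choose $u'\in\mathcal N\cap B_{a_k+g+d}$ congruent to $u$ modulo $\Lambda(T^vx;b_k,2)$. Then
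$$
f(u+p)=f(u'+p)=f'(u'+p)=f'(u')=f(u')=f(u).
$$
So $f$ and $f'$ are both $\Lambda(x;b_k,2)$-invariant. As they agree on a set of representatives, they are equal.
\end{proof}

\subsubsection{Markers}
A site $c$ is a {\em $(k,j)$-marker} of $x$ if $T^cx\sim_{a_k+2}z_j$. Since all points are charted, every site $u$ is within distance $1$ of a $(k,j)$-marker for some $j$. For the least such $j$, let $m_k(u)$ be the nearest $(k,j)$-marker to $u$, breaking ties lexicographically. This is a translation equivariant rule that depends only on the values of $x$ on $u+B_{a_k+3}$.

Consider the tubes of those $k$-regular points that have a $(k,j)$-marker at the origin, for some $j$. Call two tubes equivalent if they have the same space $V$ and differ by a translation in $V\cap\Z^d$. There are at most $M^2$ classes. Indeed, by~\eqref{charted} it suffices to consider points $T^uz_i$ with $u\in B_1$. Two such points with the same $i$ and $j$ have the form $x$ and $T^vx$, with $\|v\|\leq2$ and $T^vx\sim_{a_k+2}x$. So $v\in V(x)$, and their tubes are equivalent by Lemma~\ref{consistent}.

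Choose a representative $\tau$ of each class. Let $\Lambda_\tau$ be its stabilizer in $V\cap\Z^d$, and let $D_\tau\subseteq V\cap B_d$ be a set of representatives of $(V\cap\Z^d)/\Lambda_\tau$, which exists by Lemma~\ref{periods}. Let $U_\tau$ be the clopen set of $k$-regular points whose tube is $\tau$.

\subsubsection{Cells and tiles}
Fix $x\in X$. Whenever $T^cx\in U_\tau$, we define a {\em cell of index $k$} by
$$
C(c,\tau):=\{u\in\Z^d\colon m_k(u)\in c+D_\tau\}\subseteq c+B_{d+1}.
$$

Cells of the same index are disjoint. For if $c+D_\tau$ meets $c'+D_{\tau'}$, then $\|c'-c\|\leq2d$. By Lemma~\ref{consistent}, the two tubes have the same space $V$, so $c'-c\in V$ and $\tau'=T^{c'-c}\tau$. Hence $\tau=\tau'$ and $c'-c\in\Lambda_\tau$, and the choice of $D_\tau$ forces $c=c'$.

Every site $u$ lies in some cell. Let $k$ be least such that $\dim V_{a_k-g}(T^ux)\leq k$. Then $\dim V_{b_k+g}(T^ux)\geq k$. This is trivial for $k=0$, and otherwise follows from $b_k+g=a_{k-1}-g$. For $v\in B_g$, we have
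$$
V_{b_k+g}(T^ux)\subseteq V_{b_k}(T^{u+v}x)\subseteq V_{a_k}(T^{u+v}x)\subseteq V_{a_k-g}(T^ux),
$$
and so $T^{u+v}x$ is $k$-regular. In particular, with $m:=m_k(u)$, we have $\tau_k(T^mx)=T^w\tau$ for some representative $\tau$ and some $w\in D_\tau$. The point $T^{m-w}x$ is also $k$-regular, and by Lemma~\ref{consistent} it lies in $U_\tau$. Thus $u\in C(m-w,\tau)$.

From each cell, remove all cells of larger index, and call what remains a {\em tile}. The tiles partition $\Z^d$. The cell $C(c,\tau)$ is determined by the values of $x$ on $c+B_{a_k+d+4}$. Its intersection with the cells of index $k'>k$ is determined by these values and those on $c+B_{b_{k'}+2d+4}$. Both radii are at most $a_k+g$, and so all of these values are determined by $\tau$. Hence the tile is $c+S_\tau$, for a set $S_\tau\subseteq B_{d+1}$ that depends only on $\tau$. Sorting the points $x$ by the tile that contains the origin, we obtain
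$$
X=\bigsqcup_\tau\bigsqcup_{u\in S_\tau}T^uU_\tau.
$$
There are at most $(d+1)M^2$ towers. Each level lies in a cylinder of radius $1$, so the diameters tend to zero as $t\to\infty$.

\subsubsection{The boundary}
Fix a large $\ell$. The subshift $X$ has no periodic point, as it is minimal and not limit periodic. By compactness, for large $t$ any two $(k,j)$-markers of a point of $X$ are at Euclidean distance at least $\ell$. For a $(k,j)$-marker $c$, let $\Pi_c\subset\R^d$ be its Voronoi cell among the $(k,j)$-markers, intersected with the ball $\|\xi-c\|\leq1$. For fixed $(k,j)$, these convex sets have disjoint interiors, and $\Pi_c$ contains the Euclidean ball of radius $\ell/2$ about $c$.

If neighboring sites $u,u'$ lie in different tiles, then $m_k(u)\neq m_k(u')$ for some $k$. So the segment $[u,u']$ meets $\partial\Pi_c$ for some $j$ and some $(k,j)$-marker $c$. The Euclidean $(1+\sqrt d)$-neighborhood of $\partial\Pi_c$ lies between the dilates of $\Pi_c$ about $c$ by the factors $1\pm C/\ell$. Hence at most $C'{\rm vol}(\Pi_c)/\ell$ sites are within Euclidean distance $1$ of $\partial\Pi_c$, where $C,C'$ depend only on $d$. In every $x\in X$, the sites with a neighbor in another tile therefore have upper density at most $C'(d+1)M/\ell$. This bounds the measure of the boundary for every invariant measure. Since $\ell$ is arbitrary, $X$ has rank at most $(d+1)M^2$.\hfill\qedsymbol

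\subsection{Proof of Theorem~\ref{structure}(iv)}
The argument is modeled on Gromov's bound for Betti numbers~\cite{G}. The intersections of the sets in our cover may be complicated, but after forgetting part of each pattern they factor through tori.

For $\xi\in\R^d$, let $N_r(\xi)$ be the union of the sets $a+B_r$, where $a$ runs over the vertices of the smallest face of the unit cubical grid containing $\xi$. On $X\times\R^d$, define
$$
(x,\xi)\approx_r(x',\xi+v)\quad\text{if }v\in\Z^d\text{ and }x(u)=x'(u+v)\text{ for all }u\in N_r(\xi).
$$
The quotient $\K_r$ is a finite CW complex, and there are cellular projections $\K_r\to\K_{r'}$ for $r\geq r'$. These are the G\"ahler approximants of the hull (see~\cite{Sa}). Their inverse limit, as $rt\to\infty$, is $\Omega_X$. So $\check H^k(\Omega_X;\Q)$ is the direct limit of the spaces $H^k(\K_r;\Q)$.

Let $\BB_s:=\{\xi\in\R^d\colon\|\xi\|\leq s\}$, and let $\Sigma_s$ be the union of the faces of the grid having all vertices in $B_s$. Then $\BB_{s-1}\subseteq\Sigma_s\subseteq\BB_s$. Given an atlas, let $Z_j(r,s)$ be the image of $\{z_j\}\times\Sigma_s$ in $\K_r$. By~\eqref{charted}, these $M$ subcomplexes cover $\K_r$ whenever $r\leq\rho-1$ and $s\geq2$. For nonempty $J\subseteq\{1,\dots,M\}$, set $Z_J(r,s):=\bigcap_{j\in J}Z_j(r,s)$.

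\begin{lemma}\label{torus}
Let $s\geq2$, $s':=5ds$, and $r':=r-10ds\geq0$. The projection $Z_J(r,s)\to Z_J(r',s')$ has rank at most $\binom dq$ on $H_q(\,\cdot\,;\Q)$.
\end{lemma}
\begin{proof}
We can assume that $Z_J(r,s)$ is nonempty, and so contains a vertex. Fix $i\in J$ and set $z:=z_i$. There are $u_j\in B_s$ with $T^{u_j}z_j\sim_rT^{u_i}z$, and hence
\begin{equation}\label{overlap}
z\sim_{r-s}T^{u_j-u_i}z_j\quad\text{for all }j\in J.
\end{equation}
Let $\Lambda:=\Lambda(z;r-3s,2s)$, let $V$ be its span, and set $\Theta:=(V+\BB_s)/\Lambda$. This space deformation retracts to the torus $V/\Lambda$, so it suffices to factor the projection through $\Theta$.

If $\xi,\xi+v\in\Sigma_s$ and $(z,\xi)\approx_r(z,\xi+v)$, then $v\in B_{2s}$ and $T^vz\sim_{r-s}z$, and so $v\in\Lambda$. Thus $(z,\xi)\mapsto\xi+\Lambda$ defines a continuous map $\alpha\colon Z_i(r,s)\to\Theta$.

By Lemma~\ref{periods}, each point of $\Theta$ has a representative $\xi\in\BB_{(d+1)s}$. For such $\xi$,
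$$
N_{r'}(\xi)\subseteq B_{(d+1)s+1+r'}\subseteq B_{r-3s-4ds}.
$$
By the same lemma, two such representatives $\xi,\xi'$ of one point satisfy $(z,\xi)\approx_{r'}(z,\xi')$. So $\xi+\Lambda\mapsto(z,\xi)$ defines a map $\beta\colon\Theta\to\K_{r'}$. It is continuous because $\Theta$ is a Hausdorff quotient of the compact set of these representatives. By~\eqref{overlap}, $(z,\xi)\approx_{r'}(z_j,\xi+u_j-u_i)$ for all $j\in J$, and $\|\xi+u_j-u_i\|\leq(d+3)s\leq s'-1$. Hence $\beta(\Theta)\subseteq Z_J(r',s')$. On $Z_J(r,s)$, the projection is $\beta\circ\alpha$.
\end{proof}

Set $s_l:=2(5d)^l$ and $\rho:=2+10d(s_0+\dots+s_d)$. Define $r_0:=\rho-1$ and $r_{l+1}:=r_l-10ds_l$, so that $r_{d+1}=1$. For each $l$, the cover of $\K_{r_l}$ by the subcomplexes $Z_j(r_l,s_l)$ has a Mayer-Vietoris spectral sequence
$$
E^1_{p,q}=\bigoplus_{|J|=p+1}H_q(Z_J(r_l,s_l);\Q)\ \Longrightarrow\ H_{p+q}(\K_{r_l};\Q).
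$$
The projections induce morphisms of these spectral sequences. Fix $k\leq d$. By Lemma~\ref{torus}, the map from stage $l$ to stage $l+1$ has rank at most $e_p:=\binom M{p+1}\binom d{k-p}$ on $E^1_{p,k-p}$, and so also on its subquotient $E^\infty_{p,k-p}$. Let $0=F_{-1}\subseteq F_0\subseteq\dots\subseteq F_k$ be the associated filtration of $H_k$. Each projection then sends a subspace of codimension at most $e_p$ in $F_p$ into $F_{p-1}$. Using this for $p=k,k-1,\dots,0$ at consecutive stages, the map $H_k(\K_{r_0};\Q)\to H_k(\K_1;\Q)$ has rank at most
$$
e_0+\dots+e_k\leq\binom{M+d}{k+1}.
$$
The dual map on cohomology has the same rank. For large $t$, any given finite dimensional subspace of $\check H^k(\Omega_X;\Q)$ lies in the image of $H^k(\K_1;\Q)$, and the map $\Omega_X\to\K_1$ factors through $\K_{r_0}$. Thus $\dim\check H^k(\Omega_X;\Q)\leq\binom{M+d}{k+1}$. This completes the proof of Theorem~\ref{structure}.\hfill\qedsymbol

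\section{The limit periodic alternative}\label{sec:example}

We check that in Theorem~\ref{structure}, ``limit periodic'' cannot be replaced by ``periodic,'' even for $d=2$. The example adapts the Toeplitz sequences of Williams~\cite{W}.

Let $q_j:=2^{j+3}$, $h_0:=1$, and $h_j:=q_1\cdots q_j$. Let $(a_j)_{j\geq1}$ be a sequence of positive integers, with $a_j\leq j$, that takes every positive value infinitely often. Define words of length $h_j$ over the positive integers by
$$
W_0(a):=a,\qquad W_j(a):=W_{j-1}(a_j)\,W_{j-1}(a)^{q_j-2}\,W_{j-1}(a_j).
$$
Let $y$ be the sequence whose restriction to $[-h_j,h_j)$ is $W_j(a_{j+1})^2$ for all $j$. Set $x(s,u):=1$ if $2^{y_u}$ divides $s$ and $x(s,u):=0$ otherwise, and let $X$ be the orbit closure of $x$. The restriction of $x$ to $\Z\times[-h_j,h_j)$ recurs along $2^{j+1}\Z\times h_{j+1}\Z$, so $X$ is minimal. Since $y$ is unbounded, $x$ has no period, and so neither does any point of $X$.

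Let $E_a\subset X$ be the closed set of points whose row through the origin is a translate of the indicator of $2^a\Z$. For infinitely many $j$, the word $W_j(a)$ occurs in $y$, and the proportion of its letters equal to $a$ is at least $\prod_i(1-2/q_i)\geq\frac34$. So some ergodic measure gives $E_a$ mass at least $\frac34$. The sets $E_a$ are disjoint, and hence $X$ has infinitely many ergodic measures.

Finally, $P_X(n)=O(n^2)$. Suppose $h_{j-1}\leq n<h_j$. A subword of $y$ of length $n$ lies in some $W_j(b)W_j(b')$, where $(b,b')$ is $(a,a)$, $(a,a_{j+1})$, or $(a_{j+1},a)$ for some $a$. Each of these three words consists of five runs of period $h_{j-1}$, and so has at most $9n$ subwords of length $n$. The corresponding strips have horizontal period $2^{\max(a,j+1)}$.

Let $A$ be least with $2^A\geq2^{j+1}+n$. A value $a>A$ yields only $n\times n$ patterns already counted for $A$. Indeed, if the $n$ columns include a multiple of $2^a$, then replacing $a$ by $A$ does not change the pattern. If they do not, we replace $a$ by $A$ and translate the columns by a multiple of $2^{j+1}$ into the interval $(0,2^A)$. Since $(j+1)2^{j+1}=O(h_{j-1})$,
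$$
P_X(n)\leq27n\big((j+1)2^{j+1}+2^{A+1}\big)=O(n^2).
$$

\begin{thebibliography}{99}

\bibitem{Ad} F.~Adiceam. Open problems and conjectures related to the theory of mathematical quasicrystals. arXiv:1604.06280.

\bibitem{Bo} M.~Boshernitzan. A unique ergodicity of minimal symbolic flows with linear block growth. {\em J. Analyse Math.} {\bf 44} (1984/85), 77--96.

\bibitem{Ca} J.~Cassaigne. A counterexample to a conjecture of Lagarias and Pleasants. Unpublished, 2006.

\bibitem{CG} C.~F.~Colle and E.~Garibaldi. A modular structure theorem for minimal periodic decompositions and periodicity of configurations with $P_\eta(4,n)\leq4n$. arXiv:2606.10193.

\bibitem{Cr} D.~Creutz. Measure-theoretically mixing subshifts of minimal word complexity. arXiv:2206.10047.

\bibitem{CK1} V.~Cyr and B.~Kra. Nonexpansive $\Z^2$-subdynamics and Nivat's conjecture. {\em Trans. Amer. Math. Soc.} {\bf 367} (2015), 6487--6537.

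\bibitem{CK3} V.~Cyr and B.~Kra. The automorphism group of a shift of linear growth: beyond transitivity. {\em Forum Math. Sigma} {\bf 3} (2015), e5.

\bibitem{CK2} V.~Cyr and B.~Kra. Free ergodic $\Z^2$-systems and complexity. {\em Proc. Amer. Math. Soc.} {\bf 145} (2017), 1163--1173.

\bibitem{CK4} V.~Cyr and B.~Kra. Counting generic measures for a subshift of linear growth. {\em J. Eur. Math. Soc.} {\bf 21} (2019), 355--380.

\bibitem{DDMP1} S.~Donoso, F.~Durand, A.~Maass, and S.~Petite. On automorphism groups of low complexity subshifts. {\em Ergodic Theory Dynam. Systems} {\bf 36} (2016), 64--95.

\bibitem{DDMP2} S.~Donoso, F.~Durand, A.~Maass, and S.~Petite. Interplay between finite topological rank minimal Cantor systems, $\mathcal S$-adic subshifts and their complexity. {\em Trans. Amer. Math. Soc.} {\bf 374} (2021), 3453--3489.

\bibitem{DR} F.~Durand and M.~Rigo. Multidimensional extension of the Morse-Hedlund theorem. {\em European J. Combin.} {\bf 34} (2013), 391--409.

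\bibitem{EKM} C.~Epifanio, M.~Koskas, and F.~Mignosi. On a conjecture on bidimensional words. {\em Theoret. Comput. Sci.} {\bf 299} (2003), 123--150.

\bibitem{F} S.~Ferenczi. Rank and symbolic complexity. {\em Ergodic Theory Dynam. Systems} {\bf 16} (1996), 663--682.

\bibitem{GS} V.~S.~Grinberg and S.~V.~Sevast'yanov. Value of the Steinitz constant. {\em Funct. Anal. Appl.} {\bf 14} (1980), 125--126.

\bibitem{G} M.~Gromov. Curvature, diameter and Betti numbers. {\em Comment. Math. Helv.} {\bf 56} (1981), 179--195.

\bibitem{J} A.~Julien. Complexity and cohomology for cut-and-projection tilings. {\em Ergodic Theory Dynam. Systems} {\bf 30} (2010), 489--523.

\bibitem{KM} J.~Kari and E.~Moutot. Decidability and periodicity of low complexity tilings. In {\em STACS 2020}, LIPIcs {\bf 154}, Article 14.

\bibitem{KS} J.~Kari and M.~Szabados. An algebraic geometric approach to Nivat's conjecture. {\em Inform. and Comput.} {\bf 271} (2020), 104481. arXiv:1605.05929.

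\bibitem{LP} J.~C.~Lagarias and P.~A.~B.~Pleasants. Repetitive Delone sets and quasicrystals. {\em Ergodic Theory Dynam. Systems} {\bf 23} (2003), 831--867.

\bibitem{Le} D.~Lenz. Aperiodic linearly repetitive Delone sets are densely repetitive. {\em Discrete Comput. Geom.} {\bf 31} (2004), 323--326.

\bibitem{MH} M.~Morse and G.~A.~Hedlund. Symbolic dynamics. {\em Amer. J. Math.} {\bf 60} (1938), 815--866.

\bibitem{N} M.~Nivat. Invited talk at ICALP, Bologna, 1997.

\bibitem{QZ} A.~Quas and L.~Zamboni. Periodicity and local complexity. {\em Theoret. Comput. Sci.} {\bf 319} (2004), 229--240.

\bibitem{Sa} L.~Sadun. {\em Topology of tiling spaces}. University Lecture Series 46, Amer. Math. Soc., 2008.

\bibitem{ST} J.~W.~Sander and R.~Tijdeman. The complexity of functions on lattices. {\em Theoret. Comput. Sci.} {\bf 246} (2000), 195--225.

\bibitem{W} S.~Williams. Toeplitz minimal flows which are not uniquely ergodic. {\em Z. Wahrsch. Verw. Gebiete} {\bf 67} (1984), 95--107.

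\end{thebibliography}

\end{document}
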